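# Partial regularity for stationary polyharmonic maps of every order

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a stationary extrinsic $k$-polyharmonic map from a domain in $\mathbb R^m$ into any closed manifold is smooth outside a closed set of zero $(m-2k)$-dimensional Hausdorff measure. There is no restriction on $k$ or $m>2k$. For minimizers of the Dirichlet problem, and more generally for variationally polyharmonic maps, the result holds up to the boundary. We also show that the classical approach cannot work in this generality: for every $k\ge3$, the monotonicity formula fails in high dimensions, even for minimizers.

## 1. Introduction

Let $k\ge2$, $m>2k$ and $d=m-2k$. Let $N\subset\mathbb R^n$ be a smooth closed submanifold with nearest point projection $\pi$, and let $P(p)$ be the orthogonal projection onto $T_pN$. For $\Omega\subset\mathbb R^m$ and $u\in W^{k,2}(\Omega,N)$ put
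$$E(u)=\int_\Omega|\nabla^ku|^2 .$$
The energy $\int|\Delta^{k/2}u|^2$ differs from $E$ by a null Lagrangian and leads to the same notions.

The map $u$ is *weakly polyharmonic* if $\int\nabla^ku\cdot\nabla^k(P(u)\varphi)=0$ for all $\varphi\in C_c^\infty(\Omega,\mathbb R^n)$. It is *stationary* if it is also critical for domain variations, that is,
$$\mathcal S_X(u):=\int 2\nabla^ku\cdot[\nabla^k,X\cdot\nabla]u-|\nabla^ku|^2\operatorname{div}X=0\qquad\text{for all }X\in C_c^\infty(\Omega,\mathbb R^m).$$

Now let $\Omega$ be smooth and bounded, let $g\in C^\infty(\mathbb R^m,\mathbb R^n)$, and suppose $u-g\in W^{k,2}_0(\Omega)$. Following Altuntas [Al], we call a weakly polyharmonic $u$ *variationally polyharmonic* if it is critical for the variations $\pi(g+(u-g)\circ\phi_t)$, where $\phi_t$ is the flow of any smooth vector field tangent to $\partial\Omega$. Minimizers with Dirichlet data $g$ have this property.

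### Previous results

For harmonic maps ($k=1$), Evans [E] and Bethuel [Be] proved that the singular set of a stationary map is $\mathcal H^{m-2}$-null. The dimension $m-2$ is attained [JLY].

For $k=2$, partial regularity is due to Chang, Wang and Yang [CWY] and C. Wang [W]; see also [An]. The boundary version was proved by Gong, Lamm and Wang [GLW], assuming a boundary monotonicity inequality. Such an inequality was derived in [Al]. All these regularity results rest on monotonicity formulas.

For $k\ge3$, the critical dimension $m=2k$ was settled by Gastel and Scheven [GS], and at the boundary by Lamm and Wang [LW]. For $m>2k$, the lack of a monotonicity formula is a recognized obstacle [AY]. The best results known to me are the following.

* Angelsberg and Pumberger [AP] prove a regularity result under the additional assumption $u\in W^{k,2p}$ with $p>1$.
* Gastel [G] proves interior partial regularity for *minimizers* when $\pi_1(N)=\dots=\pi_{2k-1}(N)=0$.
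* Blatt [Bl] finds a monotonicity formula for $k=3$ in a bounded range of dimensions.

### New results

Write
$$\theta(x,r)=\sum_{a=1}^k r^{2a-m}\int_{B_r(x)}|\nabla^au|^2 .$$

**Theorem 1.** *There is $\varepsilon_0=\varepsilon_0(k,m,N)>0$ with the following property. If $u$ is stationary in $B_{2r}(x)$ and $\theta(x,2r)\le\varepsilon_0$, then $u$ is smooth in $B_r(x)$, and $r^l|\nabla^lu|\le C_l(k,m,N)$ there for all $l$. Consequently, every stationary polyharmonic map is smooth outside a relatively closed set of zero $\mathcal H^{m-2k}$ measure.*

**Theorem 2.** *Every variationally polyharmonic map, in particular every minimizer of the Dirichlet problem, belongs to $C^\infty(\overline\Omega\setminus\Sigma)$ for a closed set $\Sigma\subset\overline\Omega$ with $\mathcal H^{m-2k}(\Sigma)=0$.*

**Theorem 3.** *Let $k\ge3$ and $m\ge2k+25$. There is $\tau>0$ such that $u(x)=e^{i\tau\log|x|}$ is, on every ball, the unique minimizer of $E$ among $S^1$-valued maps with its Dirichlet data.*

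Every rescaling $u(r\,\cdot)$ of this map is a rotation of $u$ in the target. So no tangent map at $0$ is homogeneous, and every scale-invariant energy that is invariant under target isometries is constant in $r$. This rules out a monotonicity formula of the classical kind, in which constancy forces $\partial_ru=0$.

### Method

Let $f=(-\Delta)^ku$ and $\mu=|\nabla^ku|^2dx$. Section 3 shows that, at small energy, monotonicity fails only to the extent that $f$ differs from a constant vector multiple of $\mu$. Section 4 expresses $f$ in a suitable frame and bounds this difference, summed over all locations and scales, by a cubic functional $\mathcal X$. In Section 5, a stopping time argument shows that both the region where monotonicity fails and its complement contribute only a small fraction of $\mathcal X$. Hence $\mathcal X$ decays.

The scale-by-scale frame is inspired by Tao's gauge for wave maps [Ta]. Lemma 4.4 is in the spirit of Tolsa's $\alpha$-numbers [To]. We use only standard Sobolev inequalities and the linear $L^p$ and Schauder theory for $\Delta^k$ [ADN].

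## 2. Preliminaries

Constants in $\lesssim$ depend on $k,m,N$. We write $r_j=2^{-j}$, $H^k=W^{k,2}$, and $\operatorname{avg}_B$ for the mean over $B$. We denote by $\theta'$ the sum defining $\theta$ with the term $a=k$ omitted.

Extend $\pi$ and $P$ to smooth compactly supported maps on $\mathbb R^n$, with $P$ symmetric, $0\le P\le I$, and $P=P\circ\pi$ near $N$. On the unit ball we have the Gagliardo–Nirenberg inequality
$$\|w\|_{W^{a,2k/a}}\lesssim\|w\|_{H^k}^{a/k}\|w\|_\infty^{1-a/k}\qquad(1\le a\le k).\tag{2.1}$$
It implies $\|P(u)-P(p)\|_{H^k}\lesssim\|u-p\|_{H^k}$ for bounded $u$ and $p\in N$.

Call $\varphi\in C_c^\infty$ *$r$-admissible* if $|\nabla^a\varphi|\le r^{-a}$ for $0\le a\le2k$. For a distribution $T$ set
$$\|T\|_{x,r}=\sup\{r^{-d}|\langle T,\varphi\rangle|:\ \varphi\in C_c^\infty(B_r(x))\text{ is $r$-admissible}\}.$$
Define
$$\omega(x,r)=\|f\|_{x,r},\qquad \beta(x,r)=\min\{\|tf-b\mu\|_{x,r}:\ t\in\mathbb R,\ b\in\mathbb R^n,\ t^2+|b|^2=1\}.$$
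If $B_s(y)\subset B_r(x)$, the values of $\theta$, $\theta'$ and $\omega$ at $(y,s)$ are bounded by those at $(x,r)$, up to a constant depending on $r/s$. Moving all derivatives onto the test function gives
$$\beta(x,r)\le\omega(x,r)\lesssim\operatorname{avg}_{B_r(x)}\big|u-\operatorname{avg}_{B_r(x)}u\big|\lesssim\min\{1,\theta(x,r)^{1/2}\}.\tag{2.2}$$

**Lemma 2.1.** *If $u$ is weakly polyharmonic, then $\omega(x,r)\lesssim\theta(x,r)$.*

*Proof.* Rescale to $B_1$ and choose $p\in N$ with $\|u-p\|_{H^k}^2\lesssim\theta$. For admissible $\varphi$, the equation gives
$$|\langle f,P(p)\varphi\rangle|=|\langle f,(P(p)-P(u))\varphi\rangle|\lesssim\theta.$$
Since $|(I-P(p))(u-p)|\lesssim|u-p|^2$, we also have $|\langle f,(I-P(p))\varphi\rangle|\lesssim\int|u-p|^2\lesssim\theta$. ∎

Let $[T]$ be the supremum of $|\langle T,\psi\rangle|$ over $\psi\in C_c^\infty(B_1)$ with $\|\psi\|_{C^{2k+1}}\le1$.

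**Lemma 2.2.** *Let $l\le k$ and $\epsilon>0$. For every sufficiently small $\lambda>0$ there is $C$ such that all $w\in H^l(B_1)$ satisfy*
$$\sum_{a=1}^{l-1}\lambda^{2a-m}\int_{B_\lambda}|\nabla^aw|^2\le\epsilon\|w\|_{H^l}^2+C[\Delta^kw]^2 .$$

*Proof.* If $\Delta^kw=0$, the left side is at most $C_0\lambda^2\|w\|_{H^l}^2$. Fix $\lambda$ with $C_0\lambda^2<\epsilon$. The general case follows by contradiction from the compactness of $H^l\subset H^{l-1}$. ∎

**Lemma 2.3.** *Attach numbers $\gamma_Q\ge0$ to the cubes of finitely many dyadic trees, and let $\Sigma(Q)=\sum_{Q'\supsetneq Q}\gamma_{Q'}$. For every $\kappa>0$ there is $t\in(0,\kappa)$ such that the stopping cubes, defined by $\Sigma(Q)\le t<\Sigma(Q)+\gamma_Q$, satisfy*
$$\sum_{Q\text{ stopping}}\ell(Q)^d\le\kappa^{-1}\sum_{\Sigma(Q)\le\kappa}\ell(Q)^d\gamma_Q .$$
*Here $\ell(Q)$ is the side length.*

*Proof.* Average the left side over $t\in(0,\kappa)$. ∎

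## 3. A conditional monotonicity inequality

Let $w\in H^k(B_1)$ be arbitrary and put $v=x\cdot\nabla w$. Write $\theta_j=\theta(0,r_j)$ and $\theta_j'=\theta'(0,r_j)$, computed for $w$, and set
$$D_j=\sum_{a=0}^{k-1}r_j^{2a-m}\int_{B_{r_j}}|\nabla^av|^2,\qquad M_j=\sum_{a=1}^{k-2}r_j^{2a-m}\int_{B_{r_j}}|\nabla^av|^2 .$$
Then $D_j\lesssim\theta_j$ and $M_j\lesssim\theta'_j$. Since $[\nabla^k,\psi\,x\cdot\nabla]w=[\nabla^k,\psi]v+k\psi\nabla^kw$, we have
$$\mathcal S_{\psi x}(w)=2\mathcal B_\psi(w)-\int(x\cdot\nabla\psi+d\,\psi)|\nabla^kw|^2,\qquad \mathcal B_\psi(w):=\int\nabla^kw\cdot[\nabla^k,\psi]v.\tag{3.1}$$

For $I\ge1$ choose a radial nonincreasing $\psi_I\in C_c^\infty(B_1)$ with these properties:

* $\psi_I=|x|^{-d}$ for $r_I\le|x|\le\frac12$, and $\psi_I$ is constant on $B_{r_{I+1}}$;
* $x\cdot\nabla\psi_I+d\,\psi_I\ge0$ on $B_{r_I}$;
* $|\nabla^a\psi_I|\lesssim(r_I+|x|)^{-d-a}$.

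**Lemma 3.1.** *For every $w\in H^k(B_1)$ and $J\ge1$,*
$$\max_{j\le J}\theta_j+\sum_{j\le J}D_j\lesssim\theta_0+\max_{j\le J}\theta'_j+\sum_{j\le J}M_j+\max_{1\le I\le J}|\mathcal S_{\psi_Ix}(w)| .$$

*Proof.* Let $\psi$ be $\psi_I$ or $\psi_*=|x|^{-d}$. Leibniz' rule and the identity $x\cdot\nabla\nabla^{k-1}w=\nabla^{k-1}v-(k-1)\nabla^{k-1}w$ give
$$\mathcal B_\psi(w)=k\int\frac{\psi'}{|x|}|\nabla^{k-1}v|^2+\mathcal R_\psi(w).\tag{3.2}$$
The integrand of $\mathcal R_\psi$ is a sum of products $\nabla^aw\,\nabla^{a'}w$ with $1\le a\le k$ and $1\le a'\le k-1$. The coefficients are $O(|x|^{a+a'-m})$ and vanish where $\psi$ is locally constant.

We claim that there is $c_0>0$ such that, if $w$ is constant near $0$ and constant near infinity,
$$-\mathcal R_{\psi_*}(w)\ge c_0\int|x|^{-m}|v|^2-C\sum_{a=1}^{k-2}\int|x|^{2a-m}|\nabla^av|^2 .\tag{3.3}$$
By density we may take $w$ smooth. We have
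$$\int\psi_*\nabla^kw\cdot\nabla^kv=\tfrac12\int\psi_*(x\cdot\nabla+2k)|\nabla^kw|^2=0,$$
so $\mathcal B_{\psi_*}(w)=\int\psi_*(-\Delta)^kw\cdot v$.

Pass to the cylinder $\mathbb R\times S^{m-1}$, with $s=\log|x|$ and measure $|x|^{-m}dx$. There $v=\partial_sw$, and with $\xi=-\partial_s^2-\Delta_S$,
$$|x|^{2k}(-\Delta)^k=\prod_{l=0}^{k-1}\big(\xi-(m-2-4l)\partial_s+2l(m-2-2l)\big).$$
The part that is even in $\partial_s$ has no constant term, so it contributes zero when paired with $\partial_sw$. The odd part is $-p_1\partial_s$, where $p_1$ is a polynomial in $(-\partial_s^2,-\Delta_S)$. Since $\sum_l(m-2-4l)=kd$, its leading part is $kd\,\xi^{k-1}$. Its constant term is
$$c_0=(m-2)\prod_{l=1}^{k-1}2l(m-2-2l)>0 .$$

The form $\int|x|^{2k-2-m}|\nabla^{k-1}v|^2$ is invariant under dilations and $O(m)$. It is therefore also given by a polynomial $p_2$ in $(-\partial_s^2,-\Delta_S)$, which has leading part $\xi^{k-1}$ and no constant term. Hence
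$$-\mathcal R_{\psi_*}(w)=\int_{\mathbb R\times S^{m-1}}(p_1-kd\,p_2)v\cdot v .$$
The polynomial $p_1-kd\,p_2$ has degree at most $k-2$. As an operator it is thus at least $c_0-C\sum_{a=1}^{k-2}\xi^a$. This proves (3.3).

For general $w$, let $\tilde w$ equal $w$ on $\{r_I\le|x|\le\frac12\}$ and be constant on $B_{r_{I+1}}$ and outside $B_1$. We obtain $\tilde w$ by cutting $w$ off to its means over $B_{r_I}$ and $B_1$. Poincaré's inequality gives
$$|\mathcal R_{\psi_I}(w)-\mathcal R_{\psi_*}(\tilde w)|\lesssim\theta_0+(\theta_I\theta'_I)^{1/2}.$$
For $\tilde w$, the last sum in (3.3) is $\lesssim\theta_0+\theta_I'+\sum_{j\le I}M_j$. Combining (3.1)–(3.3) with the sign conditions on $\psi_I$, we obtain
$$r_I^{-d}\int_{B_{r_{I+1}}}|\nabla^kw|^2+\sum_{a=0}^{k-1}\int_{B_1\setminus B_{r_I}}|x|^{2a-m}|\nabla^av|^2\lesssim\theta_0+(\theta_I\theta_I')^{1/2}+\sum_{j\le I}M_j+|\mathcal S_{\psi_Ix}(w)|.$$
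The first term together with $\theta'_I$ controls $\theta_{I+1}$. For $I=J$, the second term together with $\theta_J$ controls $\sum_{j\le J}D_j$. Take the maximum over $I\le J$ and use Young's inequality. ∎

**Proposition 3.2.** *There is $\varepsilon_1>0$ with the following property. If $u$ is stationary in $B_1$ and $\theta(0,r_j)\le\varepsilon_1$ for $0\le j\le J$, then*
$$\max_{j\le J}\theta(0,r_j)+\sum_{j=1}^J\omega(0,r_j)^2\lesssim\theta(0,1)+\sum_{j=1}^J\beta(0,r_j)^2 .$$

*Proof.* Take $w=u$ and $\varepsilon_1\le1$. Fix $1\le j\le J$ and rescale $B_{r_j}$ to $B_1$. Write $\omega,\beta$ for the values on this ball, and put $\zeta=(\theta_{j-1}D_{j-1})^{1/2}$. We first prove
$$[\Delta^kv]\lesssim\beta+\zeta,\qquad\omega\lesssim\beta+D_{j-1}^{1/2}.\tag{3.4}$$

By stationarity and (3.1),
$$|\langle\mu,x\cdot\nabla\psi+d\,\psi\rangle|\lesssim\zeta\|\psi\|_{C^k}\qquad\text{for }\psi\in C_c^\infty(B_2).\tag{3.5}$$
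Fix a radial $\phi\in C_c^\infty(B_1)$ with $\phi\ge0$ and $\phi=1$ on $B_{1/2}$. Apply (3.5) to $s^{-d}\phi(\cdot/s)$ and integrate against $ds/s$ over $[1,2]$. This gives $\mu(B_1)\lesssim\langle\mu,\phi\rangle+\zeta$.

The only polynomials annihilated by $x\cdot\nabla$ are constants, so Poincaré's inequality gives $\theta_j\lesssim\mu(B_1)+D_j$. Also $D_j\lesssim\zeta$. With Lemma 2.1 we get
$$\omega+\mu(B_1)\lesssim\langle\mu,\phi\rangle+\zeta.\tag{3.6}$$

Let $(t,b)$ attain $\beta$, and let $c>0$ be a small constant. If $|t|\le c$, then $\langle\mu,\phi\rangle\lesssim\beta+c\,\omega$, so (3.6) gives $\omega\lesssim\beta+\zeta$. In this case put $b'=0$. Otherwise put $b'=b/t$. In both cases
$$|b'|\lesssim1,\qquad\|f-b'\mu\|_{0,1}\lesssim\beta+\zeta .$$
Since $\langle(-\Delta)^kv,\psi\rangle=-\langle f,x\cdot\nabla\psi+d\,\psi\rangle$, the first inequality in (3.4) follows from (3.5).

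For the second, (3.6) gives
$$\omega\lesssim\beta+\zeta+|b'|\langle\mu,\phi\rangle\lesssim\beta+\zeta+|\langle f,\phi\rangle|.$$
As $\phi$ is radial, $\nabla\Delta^{k-1}\phi=h(x)x$ with $h\in C_c^\infty(B_1)$. Hence $|\langle f,\phi\rangle|=|\int hv|\lesssim D_j^{1/2}$. This proves (3.4).

Return to the original scale and let $\Theta=\max_{j\le J}\theta_j$. Apply Lemma 2.2 with $\lambda=2^{-L}$ on $B_{r_{j-L}}$, both to $v$ and to $u$ minus its mean. For $L<j\le J$, (3.4) and Lemma 2.1 give
$$M_j\le\epsilon D_{j-L}+C_\epsilon\big(\beta(0,r_{j-L})^2+\varepsilon_1D_{j-L-1}\big),\qquad\theta'_j\le(C\epsilon+C_\epsilon\varepsilon_1)\Theta .$$
For $j\le L$, both quantities are at most $C_\epsilon\theta_0$. Insert these bounds in Lemma 3.1 and choose first $\epsilon$ and then $\varepsilon_1$ small. We obtain
$$\Theta+\sum_{j\le J}D_j\lesssim\theta_0+\sum_{j=1}^J\beta(0,r_j)^2.$$
The second inequality in (3.4) completes the proof. ∎

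## 4. A frame and a cubic functional

In this section $u$ is weakly polyharmonic on $B_\Lambda$, where $\Lambda=2^{m+10}$. All points lie in $B_{\Lambda/2}$. Define
$$\omega_0=\operatorname{avg}_{B_\Lambda}\big|u-\operatorname{avg}_{B_\Lambda}u\big|,\qquad\omega_j(x)=\omega(x,r_j)\quad(j\ge1),\qquad\bar\omega_j=\sum_{i=0}^j2^{i-j}\omega_i,$$
$$c_j=r_j^{-k}\omega_j\bar\omega_j^{1/2},\qquad\mathcal X(u)=\sum_{j\ge0}\int_{B_{\Lambda/2}}c_j^2 .$$
We have
$$\omega_i\le\bar\omega_i\le2^{j-i}\bar\omega_j\ \ (i\le j),\qquad\bar\omega_j\lesssim1,\qquad\bar\omega_j(y)\lesssim_A\bar\omega_j(x)\ \text{ if }|x-y|\le Ar_j.\tag{4.1}$$
The last bound holds because $\omega_i(y)\lesssim_A\omega_{\max(i-A',0)}(x)$ for $i\le j$, where $A'$ is the least integer with $2^{A'}\ge A+1$.

Fix a radial $\Phi\in C_c^\infty(B_{1/4})$ with integral $1$ and vanishing moments of orders $1,\dots,2k$. Put
$$\Phi_j=r_j^{-m}\Phi(\cdot/r_j),\qquad u_j=\Phi_j*u,\qquad z_j=|u-u_j|,\qquad P_j=P(u_j).$$
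Applying Newton's theorem $k$ times shows that $\Phi_0-\Phi_{-1}=(-\Delta)^k\Psi$ with $\Psi\in C_c^\infty(B_{1/2})$. Hence, for $j\ge1$ and $a\ge0$,
$$|\nabla^a(u_j-u_{j-1})|\lesssim_a r_j^{-a}\omega_j(x)\quad\text{on }B_{r_j/2}(x).\tag{4.2}$$
Also $|\nabla^au_0|\lesssim_a\omega_0$ for $a\ge1$. It follows that $z_j\lesssim\sum_{i>j}\omega_i$ almost everywhere, and that $|\nabla^aP_j|\lesssim r_j^{-a}\bar\omega_j$ for $1\le a\le2k$.

We also have the Carleson estimate
$$\sum_{i>j}\int_{B_{Ar_j}(x)}c_i^2\lesssim\sum_{i>j}r_i^{-2k}\int_{B_{Ar_j}(x)}\omega_i^2\lesssim_A r_j^d\,\theta(x,(A+2)r_j).\tag{4.3}$$
To see this, note that $\omega_i(y)\lesssim\operatorname{avg}_{B_{r_i}(y)}(z_i+r_i^{2k}|\Delta^ku_i|)$. Subtract a mean from $u$, cut off outside $B_{(A+1)r_j}(x)$, and use Plancherel's theorem with
$$\sum_ir_i^{-2k}\big(|1-\hat\Phi(r_i\xi)|^2+|r_i\xi|^{4k}|\hat\Phi(r_i\xi)|^2\big)\lesssim|\xi|^{2k}.$$
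In particular,
$$\omega_0^3\lesssim\mathcal X(u)\lesssim\theta(0,\Lambda).\tag{4.4}$$

For $j\ge1$ define
$$q_j=\sum_{i=0}^j2^{2k(i-j)}\omega_i\bar\omega_i+\bar\omega_jz_j+z_j^2,\qquad\sigma_j=r_j^{-2k}(\omega_jq_j+q_j^2+z_j^3),\qquad\sigma=\sum_{j\ge1}\sigma_j .$$
By (4.1), $q_j\lesssim\bar\omega_j^2+z_j^2$.

**Lemma 4.1.** *Almost everywhere, $\sum_{j\ge0}r_j^{-2k}z_j^3\lesssim\sum_{j\ge1}c_j^2$ and $\sigma\lesssim\sum_{j\ge0}c_j^2$.*

*Proof.* We have $r_j^{-2k/3}z_j\lesssim\sum_{i>j}2^{2k(j-i)/3}r_i^{-2k/3}\omega_i$ and $r_i^{-2k}\omega_i^3\le c_i^2$. Young's convolution inequality in $\ell^3$ gives the first claim.

Put $\tilde c_j=\sum_i2^{-|i-j|}c_i$. By (4.1), both $2^{2k(i-j)}\omega_i\bar\omega_i$ for $i\le j$ and $\bar\omega_j\omega_i$ for $i>j$ are at most $r_j^k\bar\omega_j^{1/2}2^{-(k-1/2)|i-j|}c_i$. Therefore $q_j\lesssim r_j^k\bar\omega_j^{1/2}\tilde c_j+z_j^2$, and so
$$\sigma_j\lesssim\tilde c_j^2+r_j^{-2k}(\omega_j^3+z_j^3).$$
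Sum over $j$. ∎

**Lemma 4.2.** *Let $j\ge1$, let $\varphi\in C_c^\infty(B_{\Lambda/3})$ be $r_j$-admissible, and let $U$ be the $r_j$-neighbourhood of its support. Then*
$$\text{(a) }\ |\langle f,(I-P_j)\varphi\rangle|\lesssim r_j^{-2k}\int_Uq_j,\qquad\text{(b) }\ |\langle f,(I-P_j)P_{j-1}\varphi\rangle|\lesssim\int_U\sigma_j .$$

*Proof.* By a partition of unity it suffices to treat $\varphi$ supported in a ball $B$ of radius $r_j/8$, with $U$ replaced by $2B$. Put
$$\tilde\omega_i=\inf_{2B}\omega_i,\qquad e_a=\sum_{i\le j}2^{a(i-j)}\tilde\omega_i,\qquad s=e_1+\operatorname{avg}_{2B}z_j .$$
By (4.2), $r_j^a|\nabla^au_j|\lesssim e_a$ on $2B$ for $1\le a\le2k$. So there is $p\in N$ with $|u_j-p|\lesssim s$ on $2B$.

(a) Replacing $P_j$ by $P(p)$ changes the pairing by $O(r_j^ds\tilde\omega_j)$, and $s\tilde\omega_j\le\operatorname{avg}_{2B}q_j$.

Let $\mathcal N(z)=(I-P(p))(\pi(z)-p)$. Then $D\mathcal N(p)=0$ and $(I-P(p))f=(-\Delta)^k\mathcal N(u)$. Moreover $|\mathcal N(u)-\mathcal N(u_j)|\lesssim sz_j+z_j^2$. Hence
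$$r_j^{-d}|\langle f,(I-P(p))\varphi\rangle|\lesssim\operatorname{avg}_{2B}(sz_j+z_j^2)+r_j^{2k}\sup_B|\nabla^{2k}\mathcal N(u_j)|.$$
The first term is $\lesssim\operatorname{avg}_{2B}q_j$.

For the second, use the chain rule and $|D\mathcal N(u_j)|\lesssim s$. It is bounded by a multiple of $e_1\operatorname{avg}_{2B}z_j$ plus finitely many products $e_{a_1}\cdots e_{a_\nu}$ with $\nu\ge2$ and $\sum a_l\ge2k$. Expand such a product and group its terms by the largest index $i$ that occurs. This bounds it by
$$C\sum_{i\le j}2^{2k(i-j)}\tilde\omega_i\Big(\sum_{l\le i}2^{l-i}\tilde\omega_l\Big)^{\nu-1}\lesssim\inf_{2B}q_j .$$

(b) Write
$$(I-P_j)P_{j-1}=(I-P_j)(P_{j-1}-P_j)+(I-P_j)P_j.$$
By (4.2), $(P_{j-1}-P_j)\varphi$ is $C\tilde\omega_j$ times an admissible function, so (a) handles the first term. The second term vanishes on $B$ unless $u_j$ leaves a fixed neighbourhood of $N$ somewhere in $B$. In that case $|\nabla u_j|\lesssim r_j^{-1}$ forces $\operatorname{avg}_{2B}z_j^3\gtrsim1$, and the trivial bound $Cr_j^d$ suffices. ∎

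Our frame is the product
$$R_j=P_jP_{j-1}\cdots P_0,\qquad R_{-1}=I .$$
All factors are contractions, so Leibniz' rule gives
$$|R_j|\le1,\qquad|\nabla^aR_j|\lesssim r_j^{-a}\max_{i\le j}\bar\omega_i\quad(1\le a\le2k).\tag{4.5}$$
For $j\ge1$ set
$$\tau_j(x)=r_j^{-d}\sum_{i\ge j}2^{j-i}\int_{B_{3r_j}(x)}\sigma_i.$$

**Lemma 4.3.** *There is $F\in L^1(B_{\Lambda/4},\mathbb R^n)$ with $\|F\|_{L^1}\lesssim\mathcal X(u)$ such that, for $x\in B_{\Lambda/8}$ and $j\ge1$,*
$$\|R_j^Tf\|_{x,r_j}\lesssim r_j^{-d}\int_{B_{2r_j}(x)}\sigma,\qquad\|R_j^Tf-F\|_{x,r_j}\lesssim\sum_{i=1}^j2^{i-j}\tau_i(x).$$

*Proof.* For a fixed test function $\varphi$, the equation gives
$$\langle f,R_J\varphi\rangle=\langle f,h_JR_{J-1}\varphi\rangle,\qquad h_J=P(u_J)-P(u).$$
Locally, $h_J$ is bounded in $H^k$ and is $O(r_J^k)$ in $L^2$. By interpolation, $\|\nabla^ah_J\|_{L^2}=O(r_J^{k-a})$. By (4.5), $h_JR_{J-1}\varphi$ is then bounded in $H^k$, and it tends to zero in $L^2$. So it tends to zero weakly in $H^k$, and $\langle f,R_J\varphi\rangle\to0$. Therefore
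$$R_j^Tf=\sum_{i>j}T_i,\qquad T_i=(R_{i-1}-R_i)^Tf .$$

Now $R_{i-1}-R_i=(I-P_i)P_{i-1}R_{i-2}$. By (4.5) and Lemma 4.2(b), $|\langle T_i,\varphi\rangle|\lesssim\int_U\sigma_i$ for $r_i$-admissible $\varphi$. This proves the first estimate.

Put $F_i=\Phi_i*T_i$ and $F=\sum_{i\ge1}F_i$. Then
$$|F_i(y)|\lesssim\operatorname{avg}_{B_{2r_i}(y)}\sigma_i,\tag{4.6}$$
so $\|F\|_{L^1}\lesssim\mathcal X(u)$ by Lemma 4.1.

Let $\varphi\in C_c^\infty(B_{r_j}(x))$ be $r_j$-admissible. For $i>j$, the function $\varphi-\Phi_i*\varphi$ is $C2^{j-i}$ times an $r_i$-admissible function. Hence
$$\sum_{i>j}\|T_i-F_i\|_{x,r_j}\lesssim\tau_j(x).$$
For $i\le j$, (4.6) gives $\|F_i\|_{x,r_j}\lesssim2^{2k(i-j)}\tau_i(x)$. Adding these bounds proves the second estimate. ∎

We next compare $F$ with $\mu$. We use the standard $2^m$ dyadic grids shifted by thirds. Every ball $B_{r_j}(x)$ lies in a cube $S_j(x)$ of side $8r_j$ from one of these grids. Let
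$$V=(F,|\nabla^ku|^2)\,\mathbf 1_{B_{\Lambda/4}},$$
a function with values in $\mathbb R^{n+1}$.

**Lemma 4.4.** *There are numbers $\Gamma(S)\ge0$, indexed by the cubes of these grids, with $\sum_S\Gamma(S)\lesssim\mathcal X(u)$ and the following property. If $x\in B_{\Lambda/8}$, $j\ge1$ and $S=S_j(x)$, then some unit vector $(b,t)\in\mathbb R^{n+1}$ satisfies*
$$\|tF-b\mu\|_{x,r_j}^2\lesssim r_j^{-2d}\,\Gamma(S)\int_S|V| .$$

*Proof.* Write $V(S)=\int_SV$, and let $\mathcal D_l(S)$ be the $l$-th generation of subcubes of $S$. Set
$$\Gamma_l(S)=\sum_{S'\in\mathcal D_l(S)}|V(S')|-|V(S)|,\qquad\Gamma(S)=\sum_{l\ge1}2^{-l}\Gamma_l(S).$$
In each grid, the sum of $|V(S)|$ over one generation increases under refinement. It always lies between $\mu(B_{\Lambda/4})$ and $\mu(B_{\Lambda/4})+\|F\|_{L^1}$. Telescoping gives $\sum_S\Gamma_l(S)\le l\|F\|_{L^1}$ in each grid, and so $\sum_S\Gamma(S)\lesssim\mathcal X(u)$.

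Choose a unit vector $e=(b,t)$ with $V(S)=|V(S)|e$. The linear map $\mathcal L(y,s)=ty-sb$ has norm at most $1$ and annihilates $e$. Hence
$$|\mathcal LV(S')|^2\le\big|V(S')-|V(S')|e\big|^2=2|V(S')|\big(|V(S')|-e\cdot V(S')\big).$$
By Cauchy–Schwarz,
$$\sum_{S'\in\mathcal D_l(S)}|\mathcal LV(S')|\le\Big(2\Gamma_l(S)\int_S|V|\Big)^{1/2}.$$
Expand an $r_j$-admissible function in dyadic martingale differences on $S$. The $l$-th difference is $O(2^{-l})$ and is constant on the cubes of $\mathcal D_l(S)$. The constant term pairs to zero with $\mathcal LV$. Summing over $l$ and using Cauchy–Schwarz again proves the lemma. ∎

## 5. The main estimate

Let $Q_0=[-\frac12,\frac12)^m$.

**Proposition 5.1.** *If $u$ is stationary in $B_\Lambda$, $\theta(0,\Lambda)\le\varepsilon$, and $\varepsilon$ is sufficiently small, then*
$$\sum_{j\ge1}\int_{Q_0}c_j^2\lesssim\sqrt\varepsilon\;\mathcal X(u).$$

*Proof.* For $x\in Q_0$ define
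$$H_J(x)=\varepsilon+\max_{0\le j\le J}\theta(x,r_j)+\sum_{j=0}^J\omega_j(x)^2,\qquad\gamma_j(x)=\tau_j(x)+r_j^{-d}\Gamma(S_j(x)).$$
Then $H_0\lesssim\varepsilon$, $H_{J+1}\lesssim H_J$, and $\sum_{j\le J}\bar\omega_j^2\lesssim H_J$. Also $\theta(x,Ar_j)\lesssim H_J(x)$ for $j\le J$ and $1\le A\le\Lambda/4$.

**Step 1. The frame is nondegenerate while $H_J$ is small.** Suppose $H:=H_J(x)\le\varepsilon_2$, where $\varepsilon_2\le\varepsilon_1$ is a small constant, and let $1\le j\le J$.

For $i\le J$ we have $\operatorname{dist}(u_i(x),N)\lesssim H^{1/2}$, so $P_i(x)$ is an orthogonal projection. By (4.2), $|P_i(x)-P_{i-1}(x)|\lesssim\omega_i(x)$. These projections therefore have the same rank, and Pythagoras' theorem gives
$$|P_i(x)\xi|^2\ge(1-C\omega_i(x)^2)|\xi|^2\qquad\text{for }\xi\in\operatorname{ran}P_{i-1}(x).$$
Thus $R_j(x)$ maps $\operatorname{ran}P_0(x)$ bijectively onto $\operatorname{ran}P_j(x)$, with inverse of norm at most $2$. Extend the inverse by an isometry $\ker P_j(x)\to\ker P_0(x)$. This gives a constant matrix $K$ with
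$$R_j(x)K=P_j(x),\qquad|\xi|\le|K\xi|\le2|\xi|\quad(\xi\in\mathbb R^n).$$

Write $I-R_jK=(P_j-R_jK)+(I-P_j)$. The first term vanishes at $x$. By (4.1) and (4.5), its derivatives of order $a\le2k$ are $O(H^{1/2}r_j^{-a})$ on $B_{r_j}(x)$. Lemma 4.2(a) handles the second term. With $\hat q_j(x)=\operatorname{avg}_{B_{2r_j}(x)}q_j$, we obtain
$$\|f-K^TR_j^Tf\|_{x,r_j}\lesssim H^{1/2}\omega_j(x)+\hat q_j(x).\tag{5.1}$$
Lemma 4.3 and absorption then give
$$\omega_j(x)\lesssim r_j^{2k}\operatorname{avg}_{B_{2r_j}(x)}\sigma+\hat q_j(x).\tag{5.2}$$

**Step 2. Smallness propagates.** We claim that there is a constant $C_1$ such that
$$\sum_{j=1}^J\gamma_j(x)\le\sqrt\varepsilon\quad\Longrightarrow\quad H_J(x)\le C_1\varepsilon.\tag{5.3}$$
Assume the left side, and assume for the moment that $H=H_J(x)\le\varepsilon_2$.

Let $A=8\sqrt m+2$. For $i\le J$ we have
$$\int_{B_{Ar_i}(x)}\sigma\lesssim r_i^dH.$$
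Indeed, apply Lemma 4.1, use (4.3) for the terms $c_l^2$ with $l>i$, and use $c_l^2\lesssim r_l^{-2k}H$ for $l\le i$.

Let $S=S_j(x)$ with $1\le j\le J$. By (4.6),
$$\sum_{i>j}\int_S|F_i|\lesssim r_j^dH,\qquad\int_S|F_i|\lesssim r_j^mr_i^{-2k}H\quad(i\le j).$$
Hence $\int_S|V|\lesssim r_j^dH$, and Lemma 4.4 gives $\|tF-b\mu\|_{x,r_j}^2\lesssim H\gamma_j(x)$.

Now
$$tf-(K^Tb)\mu=t(f-K^TF)+K^T(tF-b\mu),\qquad t^2+|K^Tb|^2\ge1.$$
So (5.1) and Lemma 4.3 imply, at the point $x$,
$$\beta(x,r_j)^2\lesssim H\gamma_j+\Big(\sum_{i=1}^j2^{i-j}\gamma_i\Big)^2+H\omega_j^2+\hat q_j^2 .$$
On $B_{2r_j}(x)$ we have $\operatorname{avg}z_j^2\lesssim H$ and $\operatorname{avg}z_j^3\lesssim\gamma_j(x)$. Therefore
$$\hat q_j^2\lesssim\bar\omega_j^4+(\operatorname{avg}z_j^2)^{1/2}\operatorname{avg}z_j^3\lesssim\bar\omega_j^4+H^{1/2}\gamma_j .$$
Sum over $j$ and apply Proposition 3.2. This yields
$$H\lesssim\varepsilon+H^2+\sqrt{\varepsilon H}.$$
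If $\varepsilon_2$ is small, it follows that $H\le C_1\varepsilon$. Since $H_0\lesssim\varepsilon$ and $H_{J+1}\lesssim H_J$, induction on $J$ removes the assumption $H_J(x)\le\varepsilon_2$ when $\varepsilon$ is small. This proves (5.3).

**Step 3. The stopped region.** For a dyadic cube $Q\subsetneq Q_0$ of side $r_j$, let $\gamma_Q=\sup_Q\gamma_j$. By bounded overlap and Lemmas 4.1 and 4.4,
$$\sum_Q\ell(Q)^d\gamma_Q\lesssim\mathcal X(u).$$
Apply Lemma 2.3 with $\kappa=\sqrt\varepsilon$. On a stopping cube $Q$ of side $r_j$, (5.3) gives $H_{j-1}\le C_1\varepsilon$. By (4.3), $\sum_{i\ge j}\int_Qc_i^2\lesssim\varepsilon\,\ell(Q)^d$. The total contribution of the stopping cubes is therefore
$$\lesssim\varepsilon\sum_{Q\text{ stopping}}\ell(Q)^d\lesssim\sqrt\varepsilon\,\mathcal X(u).$$

**Step 4. The remaining region.** Let $U_j$ be $Q_0$ minus the stopping cubes of side at least $r_j$. On $U_j$ we have $H_j\le C_1\varepsilon$. By (5.2) and $r_j^{-2k}q_j^2\le\sigma_j$,
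$$c_j(x)^2\lesssim\bar\omega_j(x)^2\operatorname{avg}_{B_{2r_j}(x)}\sigma+\sqrt\varepsilon\,\operatorname{avg}_{B_{2r_j}(x)}\sigma_j\qquad(x\in U_j).$$
Integrate over $U_j$ and sum over $j$. The second term contributes $O(\sqrt\varepsilon\,\mathcal X(u))$. By Fubini's theorem and (4.1), the first contributes at most
$$C\int\sigma(y)\sum_{j:\ B_{2r_j}(y)\cap U_j\ne\emptyset}\bar\omega_j(y)^2\,dy .$$
If $x\in B_{2r_J}(y)\cap U_J$, then $\sum_{j\le J}\bar\omega_j(y)^2\lesssim H_J(x)\lesssim\varepsilon$. So the inner sum is $O(\varepsilon)$, and the integral is $O(\varepsilon\mathcal X(u))$. ∎

## 6. Proof of Theorem 1

### Hölder continuity

Let $u$ be as in Proposition 5.1. Take $\lambda=2^{-L}$ with $\lambda\Lambda\le\frac12$, and put $u^\lambda=u(\lambda\,\cdot)$. A superscript $\lambda$ marks quantities belonging to $u^\lambda$. For $j\ge1$,
$$\omega_j^\lambda(x)=\omega_{j+L}(\lambda x),\qquad\bar\omega_j^\lambda(x)\le C_\lambda\bar\omega_{j+L}(\lambda x).$$
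Since $|\nabla u_0|\lesssim\omega_0$, we also have $\omega_0^\lambda\le C\lambda\omega_0+C_\lambda\|z_0\|_{L^3(Q_0)}$. By Lemma 4.1, (4.4) and Proposition 5.1,
$$\mathcal X(u^\lambda)\le C\lambda^3\omega_0^3+C_\lambda\sum_{j\ge1}\int_{Q_0}c_j^2\le(C\lambda^3+C_\lambda\sqrt\varepsilon)\mathcal X(u).$$
Fix $\lambda$, and then $\varepsilon\le\varepsilon_1$, so that the last factor is at most $\lambda^2$.

Now suppose $\theta(0,\Lambda)\le\delta\le\varepsilon$. Assume inductively that $\theta(0,r_j\Lambda)\le\varepsilon$ for $j\le J$. Then $\mathcal X(u(\lambda^l\cdot))\lesssim\lambda^{2l}\delta$ for $lL\le J$. By (4.4),
$$\operatorname{avg}_{B_r}\big|u-\operatorname{avg}_{B_r}u\big|\lesssim\delta^{1/3}r^{2/3}\qquad(r_J\Lambda\le r\le\Lambda).$$
By (2.2) and Proposition 3.2, $\theta(0,r_J\Lambda)\lesssim\delta^{2/3}$. For small $\delta$ this gives $\theta(0,r_{J+1}\Lambda)\le\varepsilon$, which closes the induction.

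Apply this at every centre. If $\theta(0,2)\le\varepsilon_0$ and $\varepsilon_0$ is small, Campanato's criterion gives a $C^{2/3}$ bound for $u$ on $B_{3/2}$. Moreover, $\theta$ is uniformly bounded on all small balls centred there.

### Smoothness

For compactly supported $\varphi\in H^k\cap L^\infty$, the equation gives $\langle f,\varphi\rangle=\langle f,(I-P(u))\varphi\rangle$. Expand the right side, and rewrite $(I-P(u))\nabla^ku$ by differentiating $(I-P(u))\nabla u=0$ a total of $k-1$ times. We obtain
$$\int\nabla^ku\cdot\nabla^k\varphi=\sum_{l=0}^k\int G_l\cdot\nabla^l\varphi.\tag{6.1}$$
Each $G_l$ is a sum of terms $\mathcal A(u)\nabla^{a_1}u\cdots\nabla^{a_\nu}u$, with $\mathcal A$ smooth, $\nu\ge2$, $1\le a_i\le k$ and $\sum a_i=2k-l$.

Let $0\le s\le t<k$ and $t\ge\frac23$. Say that $(s,t)$ *holds* if, uniformly for small balls, $u(x+r\,\cdot)=p+w$ on $B_1$, where $p$ is a polynomial of degree less than $k$ and
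$$|\nabla^ap|\lesssim r^a,\qquad\|w\|_{H^k}\lesssim r^s,\qquad\|w\|_\infty\lesssim r^t .$$
We have shown that $(0,\frac23)$ holds. Each step below shrinks the domain slightly.

Put $\eta=1/(3k)$ and suppose that $(s,t)$ holds. By (2.1), $\|\nabla^aw\|_{L^{2k/a}}$ is $O(r^s)$, and it is also $O(r^{2\eta})$ if $a<k$. Hölder's inequality gives, for the rescaled map,
$$\|G_l\|_{L^{2k/(2k-l)}}\lesssim r^k+r^{s+2\eta}+\mathbf 1_{l=0}\,r^{2s}.\tag{6.2}$$
This has two consequences.

1. Test (6.1) with $\chi w$, where $\chi$ is a cutoff, and use $\|w\|_{H^{k-1}}\lesssim r^{s+(t-s)/k}$. This gives
$$\int\chi|\nabla^kw|^2\lesssim r^{2s}\big(r^{2\eta}+r^{(t-s)/k}\big).$$
So $(s',t)$ holds with $s'=s+\min\{\eta,(t-s)/2k\}$. In particular, $(\eta,\frac23)$ holds.

2. If $s\ge\eta$, then (6.2) gives $\omega(x,r)\lesssim r^{\min(k,s+\eta)}$. By (4.2), $u\in C^{t'}$ for every noninteger $t'<\min(k,s+\eta)$. If $t'>t$, then $(s,t')$ holds with $p$ a Taylor polynomial.

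Alternating these steps, we reach $s\ge k-\frac14$ after finitely many of them. In the original coordinates we then have $G_k\in C^{1/2}$ and $\operatorname{avg}_{B_r}|G_l|\lesssim r^{-1/2}$ for $l<k$. Subtracting a constant from $G_k$ in (6.1) gives $\omega(x,r)\lesssim r^{k+1/2}$. By (4.2), $u\in C^{k,1/2}$.

Finally, if $u\in C^t$ for a noninteger $t>k$, then $G_k\in C^{t-k+1}$ and $G_l\in C^{t-k}$ for $l<k$. Schauder theory gives $u\in C^{t+1}$. All these estimates are uniform, which proves the first assertion of Theorem 1.

### The singular set

By (2.1), $e=\sum_{a=1}^k|\nabla^au|^{2k/a}$ is locally integrable. Hence $r^{-d}\int_{B_r(x)}e\to0$ as $r\to0$ for $\mathcal H^d$-almost every $x$. At such points $\theta(x,r)\to0$ by Hölder's inequality, so they are regular. ∎

## 7. Proof of Theorem 2

Let $w=u-g$, extended by zero to $\mathbb R^m$. **In this section $\theta$ and $\theta'$ are computed for $w$.** Constants may also depend on $\Omega$ and $g$, and all radii are small. Put $\rho=\operatorname{dist}(\cdot,\partial\Omega)$ and $\alpha=1/(4m)$.

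The variation $\pi(g+w\circ\phi_t)$ equals $\pi(w+g\circ\phi_{-t})\circ\phi_t$. So for $X$ tangent to $\partial\Omega$, criticality reads
$$\mathcal S_X(u)=2\int_\Omega\nabla^ku\cdot\nabla^k\big(P(u)\,X\cdot\nabla g\big).\tag{7.1}$$
For compactly supported $X$ the right side vanishes, so $u$ is stationary.

**Step 1. A boundary monotonicity inequality.** For $x\in\partial\Omega$ and every $J$,
$$\max_{j\le J}\theta(x,r_jR)\lesssim\theta(x,R)+R+\sum_{j\le J}\theta'(x,r_jR).\tag{7.2}$$

To prove this, pull back the radial field by a chart that flattens the boundary. This gives a smooth tangent field $Z(y)=y-x+O(|y-x|^2)$. Let $\psi\in C_c^\infty(B_r(x))$ satisfy $|\nabla^a\psi|\lesssim r^{-d-a}$. After rescaling $B_r(x)$ to $B_1$, all derivatives of $g$ are $O(r)$. So (7.1) and (2.1) give
$$|\mathcal S_{\psi Z}(w)|\lesssim r(1+\theta(x,r)).$$
Replacing $Z$ by $y-x$ costs $O(r\theta(x,r))$.

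Decompose the rescaled cutoff $\psi_I$ dyadically into such functions. The last term in Lemma 3.1 is then $\lesssim R(1+\max_{j\le J}\theta(x,r_jR))$. For small $R$ this proves (7.2).

**Step 2. An interior linear estimate.** If $B_{4r}(y)\subset\Omega$ and $\theta(y,4r)+r$ is small, then for $2\le p<\infty$,
$$r^{2k}\big(\operatorname{avg}_{B_r(y)}|\nabla^kw|^p\big)^{2/p}\lesssim_p\theta'(y,4r)+r^{2k}.\tag{7.3}$$
Indeed, after rescaling, Theorem 1 bounds the derivatives of $u$ on $B_2$. Hence $|G_l|\lesssim r^k+\sum_{a=1}^k|\nabla^aw|$, and the term $a=k$ is absent when $l=k$. Thus $w$ minus its mean solves a linear divergence-form system with principal part $(-\Delta)^k$, bounded lower-order coefficients, and data $O(r^k)$. Caccioppoli's inequality and the interior $L^p$ estimates give (7.3).

**Step 3. Linearization at the boundary.** For $x\in\partial\Omega$ put
$$W(x,r)=r^{2k-\alpha}+r^{-d}\int_{B_r(x)}(\rho/r)^{1/2}|\nabla^kw|^2 .$$
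We claim that there is $C_*$ such that, for each $\lambda\in(0,\frac14]$ and some $\delta(\lambda)>0$,
$$\theta(x,r)+r\le\delta(\lambda)\quad\Longrightarrow\quad\theta'(x,\lambda r)\le C_*\lambda^{2k}W(x,r).\tag{7.4}$$

Consider a sequence of boundary balls with $\theta(x,r)+r\to0$, and the functions $h=W(x,r)^{-1/2}w(x+r\,\cdot)$ on $B_1$. After rotations, the rescaled domains converge smoothly to a half-space. The weighted bound on $\nabla^kh$ has three consequences.

* By Hölder's and Poincaré's inequalities, $h$ is bounded in $W^{k,5/4}(B_1)$.
* It is bounded in $H^k$ on compact subsets of the open half-ball.
* Integrate from the boundary and use $\int_0^1\rho^{-1/2}d\rho<\infty$. For $a<k$, the integral of $|\nabla^ah|^2$ over the boundary strip of width $s$ in $B_{1/2}$ is $O(s)$.

So a subsequence converges strongly in $H^{k-1}(B_{1/2})$ to a function $h_\infty\in W^{k,5/4}(B_1)$ that vanishes on the lower half-ball.

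On compact subsets of the upper half-ball, (2.1) gives, for the rescaled maps,
$$\|G_l\|_{L^1}\lesssim W+rW^{1/2}+r^k=o(W^{1/2}).$$
The three terms correspond to products with at least two, exactly one, and no factors from $w$. Hence $\Delta^kh_\infty=0$ in the upper half-ball, with zero Dirichlet data on the flat boundary. Boundary regularity gives $|\nabla^ah_\infty(y)|\le C|y|^{k-a}$ on $B_{1/2}$ for $a<k$, with a universal $C$. This proves (7.4) by contradiction.

**Step 4. Energy does not concentrate at the boundary.** Fix $x_0\in\partial\Omega$ and put
$$\mathcal W=\mathcal W(x_0,R)=\theta(x_0,R)+R^{2k-\alpha}.$$
Near $x_0$, write $\partial\Omega$ as a graph over its tangent plane. For a cube $Q$ of side $\ell$ in that plane, let $x_Q$ be the boundary point over its centre. Let $\hat Q$ be the part of $\Omega$ over $Q$ at height less than $\ell$ above the graph, and let $\hat Q^+$ be its upper half.

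Fix $A$, a power of $2$, such that $B_{A\ell}(x_Q)$ contains the $\ell$-neighbourhood of $\hat Q$. Put $\gamma_Q=\theta'(x_Q,A\ell)$. If $\theta(x_Q,A\ell)+\ell$ is small, (7.3) gives
$$\int_{\hat Q^+}|\nabla^kw|^2\lesssim\ell^d\gamma_Q+\ell^m.\tag{7.5}$$

Fix a dyadic $\lambda\le\frac14$. Call the grid cubes of side $\ell_0=\lambda R/(4A)$ with $|x_Q-x_0|\le R/2$ the *top cubes*. We claim that, if $\mathcal W$ is small in terms of $\lambda$, then
$$\sum_{Q\text{ top}}\int_{\hat Q}|\nabla^kw|^2\le C\lambda R^d\mathcal W,\tag{7.6}$$
with $C$ independent of $\lambda$.

Apply Lemma 2.3 to the dyadic trees below the top cubes, with $\kappa$ small in terms of $\lambda$. Take $\mathcal W$ small in terms of $\kappa$ and $\lambda$. If $\Sigma(Q)\le\kappa$, apply (7.2) at $x_Q$, starting from radius $\ell_0$. Together with the trivial bound at larger radii, this gives
$$\theta(x_Q,s)\lesssim\kappa\qquad\text{for }\ell(Q)\le s\le R/4 .$$
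So (7.5) applies to $Q$, and (7.4) applies with $r=A\ell(Q)/\lambda$.

For a fixed side length, the balls $B_r(x_Q)$ have overlap $O(\lambda^{1-m})$. Hence the sum of $\ell(Q)^d\gamma_Q$ over the cubes of that side length with $\Sigma(Q)\le\kappa$ is
$$\lesssim\lambda R^{m-1}r^{1-\alpha}+\lambda\int_{B_R(x_0)\cap\{\rho<r\}}(\rho/r)^{1/2}|\nabla^kw|^2 .$$
Summing over $r=R/4,R/8,\dots$ yields
$$\sum_{\Sigma(Q)\le\kappa}\ell(Q)^d\gamma_Q\lesssim\lambda R^d\mathcal W.$$

The box $\hat Q$ of a stopping cube carries energy $\lesssim\kappa\,\ell(Q)^d$. By Lemma 2.3, these boxes contribute $O(\lambda R^d\mathcal W)$. The rest of the top boxes is covered by sets $\hat Q^+$ with $\Sigma(Q)\le\kappa$. By (7.5) and $\sum_Q\ell(Q)^m\lesssim\lambda R^m$, they also contribute $O(\lambda R^d\mathcal W)$. This proves (7.6).

**Step 5. Decay and smoothness.** Let $\tau$ be small and dyadic, and take $\lambda=\tau^m$. The set $\Omega\cap B_{\tau R}(x_0)$ is covered by the top boxes and by sets $\hat Q^+$ with $\ell_0<\ell(Q)\lesssim\tau R$, of total volume $O((\tau R)^m)$.

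For these larger cubes, use (7.4) with $r=R/4$. Only finitely many ratios occur, so for small $\mathcal W$ we get $\gamma_Q\lesssim(\ell(Q)/R)^{2k}\mathcal W$. By (7.5) and (7.6),
$$\int_{B_{\tau R}(x_0)}|\nabla^kw|^2\lesssim\tau^mR^d\mathcal W .$$
Since $w$ vanishes outside $\Omega$, Poincaré's inequality gives $\theta(x_0,\tau R)\le C\tau^{2k}\mathcal W$, with $C$ independent of $\tau$. Fixing $\tau$ small, we obtain
$$\mathcal W(x_0,\tau R)\le\tau^{2k-2\alpha}\mathcal W(x_0,R)$$
whenever $\mathcal W(x_0,R)$ is below a fixed threshold.

Suppose that $\theta(x_0,r)\to0$ as $r\to0$. Iteration gives $\theta(x,r)\le Cr^{2k-2\alpha}$ for all boundary points $x$ near $x_0$ and all small $r$. By (7.3) with $p=3m$,
$$\operatorname{avg}_{\hat Q^+}|\nabla^kw|^{3m}\le C\ell(Q)^{-3/4}.$$
Summing over $Q$ shows that $u\in W^{k,3m}$ near $x_0$, up to the boundary.

In (6.1) we now have $G_k\in C^{1/3}$ and $G_l\in L^{3m/2}$ for $l<k$. So $(-\Delta)^ku$ is a $k$-fold divergence of a $C^{1/3}$ field. Boundary Schauder theory gives $u\in C^{k,1/3}$, and then $u\in C^\infty$ as in Section 6.

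Finally, $w\in H^k\cap L^\infty(\mathbb R^m)$, so $\theta(x,r)\to0$ for $\mathcal H^d$-almost every $x$. Together with Theorem 1, this proves Theorem 2. ∎

## 8. Proof of Theorem 3

Since $m>2k$, the map $u=|x|^{i\tau}$ lies in $W^{k,2}_{\rm loc}\cap W^{2k,1}_{\rm loc}$. Direct computation gives
$$(-\Delta)^ku=p(\tau)|x|^{-2k}u,\qquad p(\tau)=\prod_{l=0}^{k-1}(2l-i\tau)(d+2l+i\tau).$$
We have $p(\tau)=|p(\tau)|e^{-iA(\tau)}$, where
$$A(\tau)=\sum_{l=0}^{k-1}\Big(\arctan\frac{\tau}{2l}-\arctan\frac{\tau}{d+2l}\Big),\qquad\arctan\frac\tau0:=\frac\pi2 .$$
Clearly $A(0+)=\pi/2$. Each summand is positive and increasing in $d$. So for $k\ge3$ and $d\ge25$, we have $A(7)\ge\frac{3\pi}2-\vartheta$, where $\vartheta$ is the sum of the arguments of
$$7+2i,\quad7+4i,\quad25+7i,\quad27+7i,\quad29+7i .$$
The bound $\arctan s\le s$ gives $\vartheta<\pi$. The product of the five numbers has real part $12450>0$, so $\vartheta<\pi/2$. Thus $A(7)>\pi$, and there is $\tau\in(0,7)$ with $p(\tau)=-c<0$.

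We finish with the comparison argument of Jäger and Kaul [JK]. Let $u+w$ be an $S^1$-valued competitor with $w\in W_0^{k,2}$. Then $2u\cdot w=-|w|^2$, and therefore
$$E(u+w)-E(u)=\int|\nabla^kw|^2-2c\int\frac{u\cdot w}{|x|^{2k}}=\int|\nabla^kw|^2+c\int\frac{|w|^2}{|x|^{2k}} .$$
This is positive unless $w=0$. ∎
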